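\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,esint,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\newcommand{\ahom}{\overline{\mathbf{a}}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The obstacle problem in periodic media]{The obstacle problem in periodic media: approximation at singular points, entire solutions and the microscopic free boundary}
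\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the obstacle problem with symmetric, bounded measurable coefficients of period $\ep$. We prove that every solution lies within $C\ep^2$ of the two-scale expansion of an exact solution of the homogenized obstacle problem. Nothing is assumed about the free boundary, so the estimate also holds at singular points. We deduce a classification of entire solutions in every dimension $d\ge2$. Up to bounded errors they are in one-to-one correspondence with the classical ones, and a contact set containing a large ball lies at finite distance from a half-space, an ellipsoid, a paraboloid or a cylinder. We also answer a question of Aleksanyan and Kuusi on the uniform regularity of the free boundary at the scale $\ep$. Such regularity is characterized by a cell problem, holds at small contrast, and fails for some analytic scalar coefficients.
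\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This manuscript is about the obstacle problem in a periodic medium. Fix $d\geq2$, a bounded Lipschitz domain $U\subset\R^d$ and $\ep\in(0,1]$. Given a periodic elliptic matrix field $\a$ and a positive periodic function $f$, write $\a^\ep=\a(\cdot/\ep)$ and $f^\ep=f(\cdot/\ep)$, and minimize
\[
J_\ep[v]=\int_U \tfrac12\nabla v\cdot\a^\ep\nabla v+f^\ep v
\]
among nonnegative functions with prescribed boundary values. The minimizer is a weak solution of
\begin{equation}\label{e.het}
\nabla\cdot(\a^\ep\nabla u^\ep)=f^\ep\chi_{\{u^\ep>0\}},\qquad u^\ep\geq0 .
\end{equation}
For a solution $u$ we write $\varLambda(u)=\{u=0\}$ for the \emph{contact set}, $\varOmega(u)=\{u>0\}$ for its complement, and $\varGamma(u)=\partial\varOmega(u)\cap U$ for the \emph{free boundary}.

For constant coefficients, Caffarelli \cite{C77,C98} divided the free boundary into regular points, near which it is smooth, and singular points, at which the contact set has density zero. The singular set is now understood in great detail \cite{FS,FRS}. Eberle, Figalli and Weiss \cite{EFW} completed the classification of entire solutions.

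Avellaneda and Lin \cite{AL1,AL2} showed that linear periodic operators inherit the regularity theory and the Liouville theorems of their homogenized limits; see also \cite{MS,AKS}, and \cite{CL} for the Monge--Amp\`ere equation. For \eqref{e.het}, Blank and Hao \cite{BH} proved quadratic growth and nondegeneracy. The closest earlier work is that of Aleksanyan and Kuusi \cite{AK}, which also covers random media. They proved an algebraic rate of homogenization and a large-scale $C^{1,1}$ estimate. At points where the contact set has positive density, they approximated $u^\ep$ in $B_r$ by a half-space solution, with a homogenization error $r^2(\ep/r)^\alpha$ for a small $\alpha>0$.

Three matters remain open after \cite{AK}.
\begin{enumerate}
\item What does the free boundary look like where the contact set is thin?
\item What are the entire solutions?
\item For smooth periodic $\a$, is the free boundary regular near a regular point, uniformly in $\ep$? The theory of \cite{AK} applies above the scale $C\ep$ and that of Caffarelli below $c\ep$. The question is posed in \cite[Section 1.2]{AK}, where a sufficient condition or a counterexample is asked for.
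\end{enumerate}
We address all three in the periodic setting. Related problems are treated in \cite{AF}, for oscillating obstacles with a regular limiting free boundary, and in \cite{Fe}, for the one-phase problem. Local perturbations of classical entire solutions are studied in \cite{ESWS}.

\subsection{The homogenized obstacle problem}
Throughout, $\a$ is symmetric, $\a$ and $f$ are measurable and $\Z^d$-periodic, and for some $\lambda\geq1$
\begin{equation}\label{e.ell}
\lambda^{-1}I\leq\a\leq\lambda I,\qquad \lambda^{-1}\leq f\leq\lambda .
\end{equation}
Let $\langle\cdot\rangle$ denote the mean of a periodic function. The correctors $\phi=(\phi_1,\dots,\phi_d)$ are the periodic, mean-zero solutions of $\nabla\cdot\a(e_i+\nabla\phi_i)=0$, and $\phi^\ep=\phi(\cdot/\ep)$. With $\ahom e_i=\langle\a(e_i+\nabla\phi_i)\rangle$ and $\bar f=\langle f\rangle$, the homogenized problem is
\begin{equation}\label{e.hom}
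\nabla\cdot(\ahom\nabla\ub)=\bar f\chi_{\{\ub>0\}},\qquad\ub\geq0 .
\end{equation}
Its half-space solutions are
\[
h_{e,t}(x)=\frac{\bar f}{2}\,\frac{(x\cdot e-t)_+^2}{e\cdot\ahom e},\qquad e\in\partial B_1,\ t\in\R .
\]
Unless we say otherwise, constants depend only on $(d,\lambda)$.

\subsection{Summary of main results}
Our first theorem is the source of the others. Its hypothesis is satisfied whenever the contact set meets $B_{1/2}$.

\begin{theorem}\label{t.main}
Let $u^\ep$ solve \eqref{e.het} in $B_1$, with $\inf_{B_{1/2}}u^\ep\leq1$. Then there is a solution $\ub$ of \eqref{e.hom} in $B_{3/4}$ such that $\|\ub\|_{C^{1,1}(B_{2/3})}\leq C$ and
\begin{equation}\label{e.main}
\bigl\|u^\ep-\ub-\ep\,\phi^\ep\cdot\nabla\ub\bigr\|_{L^\infty(B_{1/2})}\leq C\ep^2 .
\end{equation}
\end{theorem}

The function $\ub$ depends on $u^\ep$: its boundary values are local averages of $u^\ep$. Thus \eqref{e.main} is an interior regularity estimate, and no boundary layer enters it. The order $\ep^2$ is optimal. Indeed, if $\a=I$ and $f$ is not constant, there are positive solutions equal to a fixed quadratic polynomial plus $\ep^2$ times a nonconstant $\ep$-periodic function. Moreover, $\ep^2$ is the size of a solution at distance $\ep$ from its free boundary. Hence \eqref{e.main} resolves the geometry down to a bounded number of periods, even near singular points.

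\begin{corollary}\label{c.geom}
In the setting of Theorem~\ref{t.main}, suppose that $\ep\leq1/C$. Then
\begin{equation}\label{e.sqrt}
\bigl\|\sqrt{u^\ep}-\sqrt{\ub}\,\bigr\|_{L^\infty(B_{1/2})}\leq C\ep .
\end{equation}
Every point of $\varOmega(u^\ep)\cap B_{1/4}$ lies within $C\ep$ of $\varOmega(\ub)$, and the same holds with $u^\ep$ and $\ub$ exchanged. Furthermore,
\begin{equation}\label{e.mink}
\bigl|\{x\in B_{1/4}:\dist(x,\varGamma(u^\ep))<r\}\bigr|\leq Cr\qquad\text{for all }r\geq\ep .
\end{equation}
\end{corollary}

An \emph{entire solution} of \eqref{e.het} will mean a solution in $\R^d$ with $\ep=1$. No growth condition is imposed. The next result extends the classification of \cite{EFW} to periodic media.

\begin{theorem}\label{t.entire}
There is a constant $C_0$ such that the following statements hold.
\begin{enumerate}
\item[(i)] For every entire solution $u$ of \eqref{e.het} there is an entire solution $\ub$ of \eqref{e.hom} with
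\begin{equation}\label{e.assoc}
\|u-\ub-\phi\cdot\nabla\ub\|_{L^\infty(\R^d)}\leq C_0 .
\end{equation}
\item[(ii)] For every entire solution $\ub$ of \eqref{e.hom} there is an entire solution $u$ of \eqref{e.het} satisfying \eqref{e.assoc}. This correspondence is a bijection once solutions with bounded difference are identified on each side.
\item[(iii)] Two entire solutions $u,u'$ of \eqref{e.het} with bounded difference are ordered. There is $c\in\R$ such that $\fint_{B_r}|u'-u-c|\to0$ as $r\to\infty$ and $|c|=\sup|u'-u|$. In particular, $u$ and $c$ determine $u'$.
\item[(iv)] Let $u\not\equiv0$ be an entire solution of \eqref{e.het} whose contact set contains a ball of radius $C_0$. Then $\varLambda(u)$ is at finite Hausdorff distance from a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
\end{enumerate}
\end{theorem}

In particular, as we check in Section~\ref{s.entire}, for each $(e,t)$ there is exactly one entire solution $U_{e,t}$ of \eqref{e.het} such that
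\[
U_{e,t}-h_{e,t}-\phi\cdot\nabla h_{e,t}\in L^\infty(\R^d).
\]
We call these the \emph{planar solutions}, by analogy with the plane-like minimizers of \cite{CdlL}. They solve the cell problem for the free boundary.

We say that a solution $u^\ep$ in $B_1$ is \emph{$\delta$-flat in the direction $e$} if
\[
\ep\leq\delta\qquad\text{and}\qquad\|u^\ep-h_{e,0}\|_{L^\infty(B_1)}\leq\delta .
\]
For small $\ep$, this holds after rescaling around any regular free boundary point of $\lim_{\ep\to0}u^\ep$. By \cite[Theorem 1.2]{AK}, it also describes the large-scale regular points of that paper. When half-space solutions are replaced by planar ones, the homogenization error of \cite{AK} disappears.

\begin{theorem}\label{t.flat}
There are $\delta_0,\alpha\in(0,1)$ with the following property. Let $u^\ep$ be $\delta_0$-flat and let $\ub$ be given by Theorem~\ref{t.main}. Then $\varGamma(\ub)\cap B_{1/4}$ is an analytic graph, and every $x\in\varGamma(u^\ep)\cap B_{1/8}$ lies within $C\ep$ of a point $y\in\varGamma(\ub)$. If $\nu$ is the unit normal at $y$ pointing into $\varOmega(\ub)$, then
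\begin{equation}\label{e.planar}
\bigl\|u^\ep-\ep^2U_{\nu,\,\nu\cdot y/\ep}(\cdot/\ep)\bigr\|_{L^\infty(B_r(x))}\leq Cr^{2+\alpha}\qquad\text{for all }r\in[\ep,\tfrac1{16}].
\end{equation}
\end{theorem}

Our last theorem answers question (3). We say that $\varGamma(u)$ is \emph{$\tau$-Lipschitz in a ball $B$} if, after a rotation, $\varLambda(u)\cap B=\{x_d\leq\gamma(x')\}\cap B$ for a function $\gamma$ with Lipschitz constant at most $\tau$.

\begin{theorem}\label{t.question}
Suppose that $\a$ and $f$ are smooth.
\begin{enumerate}
\item[(a)] For each direction $e$, the following are equivalent.
\begin{itemize}
\item None of the solutions $U_{e,t}$, $t\in\R$, has a singular free boundary point.
\item For every $\tau\in(0,1)$ there are $\delta,c>0$ such that, whenever $u^\ep$ is $\delta$-flat in the direction $e$, its free boundary is $\tau$-Lipschitz in $B_{c\ep}(x)$ for all $x\in\varGamma(u^\ep)\cap B_{1/8}$.
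\end{itemize}
\item[(b)] For every $\tau\in(0,1)$ there is $\delta(\tau,d)>0$ such that, if $\|\a-I\|_{C^2}+\|f-1\|_{C^1}\leq\delta$ and $u^\ep$ is $\delta$-flat, then $\varGamma(u^\ep)$ is $\tau$-Lipschitz in the whole of $B_{1/8}$.
\item[(c)] In every dimension $d\geq2$ there is a real analytic scalar field $\a$ such that, with $f\equiv1$, the conditions in \emph{(a)} fail for every $e$. Moreover, there are $\delta,C>0$ such that, for every $\delta$-flat solution and every $x\in\varGamma(u^\ep)\cap B_{1/8}$, the ball $B_{C\ep}(x)$ contains a compact connected component of $\varLambda(u^\ep)$ with nonempty interior. The same is true for all smooth fields that are close to $\a$ in $L^\infty$.
\end{enumerate}
\end{theorem}

Let us describe the proof of Theorem~\ref{t.main}, taking $\ep=1$ and $\ahom=I$. We test \eqref{e.het} with the two-scale expansion of an averaging kernel. The resulting identity says that a local average $v$ of $u$ solves the classical obstacle problem, up to a term $P(\nabla)v$ of order four and harmless errors. The term of order three vanishes because $\a$ is symmetric.

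The potential of $P(\nabla)v$ is an even singular integral of $\nabla^2v$. In a ball of radius $R$ the obvious bound for it is $\log R$, which would say nothing about entire solutions. We remove the logarithm by showing that such integrals are bounded for \emph{all} solutions of the classical problem, singular ones included. An absorption argument then transfers the bound to $v$. Periodicity is essential to this proof, and we make no claim about random media.

\subsection{Organization of the manuscript}
Section~\ref{s.back} collects known facts. Theorem~\ref{t.main} and its corollary are proved in Section~\ref{s.homog}, and Theorem~\ref{t.entire} in Section~\ref{s.entire}. Section~\ref{s.fb} contains the proofs of Theorem~\ref{t.flat} and of parts (a) and (b) of Theorem~\ref{t.question}. The example of part (c) is constructed in Appendix~\ref{s.example}.

\section{Background theory}\label{s.back}

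\subsection{Notation}
Repeated indices are summed, and $L=\nabla\cdot\a\nabla$. In Section~\ref{ss.corr} and in Sections~\ref{s.homog} and~\ref{s.entire} we use \emph{normalized coordinates}. That is, we rescale to $\ep=1$, substitute $x\mapsto\ahom^{-1/2}x$ and divide by $\bar f$, so that
\[
\ahom=I,\qquad\bar f=1 .
\]
The period lattice becomes $\mathcal L$, with a centered cell $Q$, and balls become ellipsoids of bounded eccentricity. The expression $\phi\cdot\nabla\ub$ is invariant under this substitution.

Fix a radial function $\rho\in C_c^\infty(B_1)$ with $\rho\geq0$, $\int\rho=1$ and $\rho>0$ on $\overline B_{1/2}$. Put $\rho_s=s^{-d}\rho(\cdot/s)$. Let $N$ be the fundamental solution of $\Delta$, and set
\[
\sigma^0=N-N*\rho_1,\qquad\sigma=N*(\rho_{1/2}-\rho_1),\qquad\sigma_s=s^{2-d}\sigma(\cdot/s).
\]
By Newton's theorem, $\sigma^0\in L^1$ and $\sigma\in C^\infty$ are radial and compactly supported in $B_1$. They satisfy
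\begin{equation}\label{e.sigma}
\Delta\sigma^0=\delta_{\{0\}}-\rho_1,\qquad\Delta\sigma_s=\rho_{s/2}-\rho_s ,
\end{equation}
where $\delta_{\{0\}}$ is the Dirac mass at the origin.

\subsection{Homogenization theory and known estimates}\label{ss.corr}
Let $q_i=\a(e_i+\nabla\phi_i)$. Let $\psi_{ij}=\psi_{ji}$ and $\psi_0$ be the periodic, mean-zero solutions of
\[
\nabla\cdot r_{ij}=\delta_{ij}-\tfrac12(q_i\cdot e_j+q_j\cdot e_i),\qquad L\psi_0=f-1,
\]
where $r_{ij}=\a\bigl(\nabla\psi_{ij}+\tfrac12(\phi_ie_j+\phi_je_i)\bigr)$. For smooth $\zeta$, define
\[
T\zeta=\zeta+\phi_i\partial_i\zeta+\psi_{ij}\partial_{ij}\zeta,\qquad b_{ijk}=r_{ij}\cdot e_k,\qquad\B_{ijk}=\psi_{ij}\a e_k .
\]
The following lemma is classical; see for instance \cite{COV} for the vanishing of the third-order tensor.

\begin{lemma}\label{l.T}
The functions $\phi_i,\psi_{ij},\psi_0$ are bounded by $C$, and $\|b_{ijk}\|_{L^2(Q)}\leq C$. For smooth $\zeta$,
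\begin{equation}\label{e.LT}
LT\zeta=\Delta\zeta+b_{ijk}\partial_{ijk}\zeta+\nabla\cdot(\B_{ijk}\partial_{ijk}\zeta)
\qquad\text{and}\qquad\langle b_{ijk}\rangle\partial_{ijk}\zeta=0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\a\nabla T\zeta=q_i\partial_i\zeta+r_{ij}\partial_{ij}\zeta+\B_{ijk}\partial_{ijk}\zeta$. Taking the divergence gives the first identity. Energy estimates bound the correctors in $H^1(Q)$. The $L^\infty$ bounds follow from De Giorgi's estimate, applied to $Tx_i$, $T(x_ix_j)$ and $\psi_0$, on each of which $L$ gives a bounded function.

Fix $\xi\in\R^d$ and let $\varphi=\xi_i\phi_i$ and $\psi=\xi_i\xi_j\psi_{ij}$. Test the equation for $\varphi$ with $\psi$ and the equation for $\psi$ with $\varphi$. Since $\a$ is symmetric, we obtain
\[
\langle\xi\cdot\a\nabla\psi\rangle=-\langle\nabla\varphi\cdot\a\nabla\psi\rangle
=\langle\varphi\nabla\varphi\cdot\a\xi\rangle-\langle\varphi\,\xi\cdot\a(\xi+\nabla\varphi)\rangle=-\langle\varphi\,\xi\cdot\a\xi\rangle .
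\]
This says that $\langle b_{ijk}\rangle\xi_i\xi_j\xi_k=0$.
\end{proof}

In particular, if $p$ is a quadratic polynomial with $\Delta p=1$, then
\begin{equation}\label{e.poly}
L(Tp+\psi_0)=f .
\end{equation}
We also use the large-scale $C^{1,1}$ estimate of Avellaneda and Lin \cite{AL2}, which follows from \cite[Theorem 1.1]{AKS} and De Giorgi's estimate. If $Lw=0$ in $B_R(x)$, then there is an affine function $\ell$ such that
\begin{equation}\label{e.AL}
\|w-T\ell\|_{L^\infty(B_r(x))}\leq C(r/R)^2\|w\|_{L^\infty(B_R(x))}\qquad\text{for }1\leq r\leq R/2 .
\end{equation}
Finally, a nonnegative supersolution $w$ in $B_{2r}(x)$ obeys the weak Harnack inequality \cite[Theorem 8.18]{GT}:
\begin{equation}\label{e.wH}
\fint_{B_r(x)}w\leq C\inf_{B_r(x)}w .
\end{equation}

\subsection{The obstacle problem}
The next lemma requires only \eqref{e.ell}. Part (i) is Harnack's inequality, and (ii) is \cite[Theorem 3.9]{BH}. Part (iii) is immediate from the equation. Part (iv) follows from (ii), De Giorgi's estimate and the variational characterization of solutions in \cite{BH}.

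\begin{lemma}\label{l.rough}
Let $u$ and $u'$ solve \eqref{e.het} in $B_{2r}(x)$.
\begin{enumerate}
\item[(i)] \emph{Quadratic growth:} $\sup_{B_r(x)}u\leq C(\inf_{B_r(x)}u+r^2)$.
\item[(ii)] \emph{Nondegeneracy:} if $x\in\overline{\varOmega(u)}$, then $\sup_{B_r(x)}u\geq cr^2$.
\item[(iii)] The functions $(u-u')_\pm$ and $|u-u'|$ are subsolutions.
\item[(iv)] A locally bounded sequence of solutions, with fixed or uniformly convergent coefficients, has a subsequence converging locally uniformly to a solution. Limits of free boundary points are free boundary points.
\end{enumerate}
\end{lemma}

For the constant-coefficient theory we refer to \cite{C77,C98,PSU}, and to \cite{KN} for higher regularity.

\begin{lemma}\label{l.classical}
Let $\ub$ solve \eqref{e.hom} in $B_1$.
\begin{enumerate}
\item[(i)] If $\ub\leq M$ and $r<1$, then $\|\ub\|_{C^{1,1}(B_r)}\leq C$ and $|\{0<\ub<s^2\}\cap B_r|\leq Cs$ for all $s>0$, where $C=C(r,M,d,\lambda)$.
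\item[(ii)] For each $\delta\in(0,1)$ there are $r_0\in(0,\frac12]$ and $C_\delta$ such that the following holds. If $0\in\varGamma(\ub)$ and $|\varLambda(\ub)\cap B_r|\geq\delta|B_r|$ for some $r\leq r_0$, then $\varGamma(\ub)$ is a smooth graph in $B_{r/C_\delta}$, with curvature at most $C_\delta/r$. In particular, there is a half-space $\Pi$ with $0\in\partial\Pi$ such that
\[
|(\varLambda(\ub)\triangle\Pi)\cap B_s|\leq C_\delta\,(s/r)\,|B_s|\qquad\text{for all }s\leq r .
\]
\item[(iii)] If $\|\ub-h_{e,0}\|_{L^\infty(B_1)}\leq\delta$ and $\delta$ is small, then $\varGamma(\ub)\cap B_{1/2}$ is an analytic graph. Its unit normals $\nu(y)$, pointing into $\varOmega(\ub)$, tend to $e$ uniformly as $\delta\to0$. For $y$ on this graph, $h_y=h_{\nu(y),\nu(y)\cdot y}$ satisfies
\[
|\ub(z)-h_y(z)|+|z-y|\,|\nabla\ub(z)-\nabla h_y(z)|\leq C|z-y|^3\qquad\text{for }z\in B_{1/4}(y).
\]
\end{enumerate}
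\end{lemma}

Entire solutions of \eqref{e.hom} are convex and satisfy $|\nabla^2\ub|\leq C$. Those whose contact set has empty interior are quadratic polynomials. The others are described by the following result.

\begin{theorem}[{\cite[Theorem 1.1]{EFW}}]\label{t.EFW}
Let $\ub\not\equiv0$ be an entire solution of \eqref{e.hom} whose contact set has nonempty interior. Then $\varLambda(\ub)$ is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
\end{theorem}

Conversely, it is classical that every ellipsoid is the contact set of an entire solution; see \cite[Section 1.1]{EFW}.

When $\a$ and $f$ are smooth, each free boundary point $y$ of a solution $u$ is of one of two kinds \cite{FGS}. It is \emph{regular} if the blow-ups $r^{-2}u(y+r\,\cdot)$ converge to a half-space solution for the coefficients frozen at $y$. Otherwise it is \emph{singular}, and the contact set has density zero at $y$.

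\section{Homogenization of the obstacle problem}\label{s.homog}

We prove Theorem~\ref{t.main} in three stages. The first two involve only the classical problem
\begin{equation}\label{e.lap}
\Delta\ub=\chi_{\{\ub>0\}},\qquad\ub\geq0 .
\end{equation}

\subsection{A Dini estimate for the contact set}
We first show that the density of the contact set is summable over all the scales at which the free boundary is not yet flat. The proof follows an average of the Hessian across scales. Tracking such a quadratic approximation is an idea familiar from \cite{ALS}.

\begin{lemma}\label{l.dini}
Let $\ub$ solve \eqref{e.lap} in $B_1$, with $0\in\varGamma(\ub)$, and set $\theta(r)=|\varLambda(\ub)\cap B_r|/|B_r|$. There are $r_*\in[0,1]$ and a half-space $\Pi$ with $0\in\partial\Pi$ such that
\[
\int_{r_*}^1\theta(r)\,\frac{dr}{r}\leq C(d)
\qquad\text{and}\qquad
\frac{|(\varLambda(\ub)\triangle\Pi)\cap B_s|}{|B_s|}\leq C(d)\frac{s}{r_*}\quad\text{for }0<s\leq r_* .
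\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{l.rough}(i) and~\ref{l.classical}(i), $|\nabla^2\ub|\leq C(d)$ in $B_{1/2}$. For $r\leq\frac12$, set
\[
u_r=r^{-2}\ub(r\,\cdot),\qquad A(r)=\int\rho\,\nabla^2u_r=\int\rho_r\nabla^2\ub .
\]
Then $|A(r)|\leq C(d)$.

\emph{Step 1.} We claim that for every $\tau>0$ there are $k\geq2$ and $\delta\in(0,1)$ such that, if $kr\leq\frac12$ and $\theta(kr)\leq\delta$, then
\begin{equation}\label{e.thin}
\tr A(r)\geq\tfrac12\qquad\text{and}\qquad\sup_{y\in B_1}\bigl|u_r(y)-\tfrac12y\cdot A(r)y\bigr|\leq\tau .
\end{equation}
Otherwise, take a sequence of counterexamples with $k=j$ and $\delta=j^{-d-1}$. The rescaled functions vanish to first order at the origin and have bounded Hessians in $B_j$. Their contact sets in $B_j$ have measure at most $|B_1|/j$. A subsequence therefore converges in $C^1_{\mathrm{loc}}$ to a function with bounded Hessian and Laplacian one, vanishing to first order at the origin. This limit is a quadratic form, and the matrices $A(r)$ converge to its Hessian. This is a contradiction.

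\emph{Step 2.} We differentiate $A$. Let $\mu\in C_c^\infty(B_1)$ be the radial function with $\nabla\mu(y)=y\rho(y)$. Then $r\partial_r\rho_r=-r^{-d}(\Delta\mu)(\cdot/r)$. Integrating by parts and using $\int\nabla^2\mu=0$, we get
\[
rA'(r)=-\int\Delta\mu\,\nabla^2u_r=-\int\nabla^2\mu\,\Delta u_r=\int_{\varLambda(u_r)}\Bigl(\rho I+\frac{\rho'(|y|)}{|y|}\,y\otimes y\Bigr)dy .
\]
If \eqref{e.thin} holds, then $|y\cdot A(r)y|\leq2\tau$ on $\varLambda(u_r)\cap B_1$. Since $\rho'(|y|)/|y|$ is bounded, taking the scalar product with $A(r)$ gives
\begin{equation}\label{e.mono}
\frac r2\frac{d}{dr}|A(r)|^2\geq c_1\theta(r/2)-C_1\tau\,\theta(r),
\end{equation}
with dimensional constants $c_1,C_1>0$. We fix $\tau=c_1/(2C_1)$, and with it $k$ and $\delta$.

\emph{Step 3.} Let $r_0$ be given by Lemma~\ref{l.classical}(ii), and let
\[
r_*=\sup\{r\leq r_0:\theta(r)\geq\delta\},
\]
with $r_*=0$ if this set is empty. If $r_*>0$, then $\theta(r_*)\geq\delta$, and Lemma~\ref{l.classical}(ii) gives the second assertion.

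Inequality \eqref{e.mono} holds for $r_*<r<r_0/k$. For $s$ in this range, put $I_s=\int_s^{r_0/k}\theta(r)\,dr/r$. Since $\theta\leq1$, integrating \eqref{e.mono} against $dr/r$ yields
\[
c_1(I_s-\log2)-\tfrac12c_1I_s\leq C(d).
\]
Let $s\downarrow r_*$. The scales between $r_0/k$ and $1$ contribute at most $\log(k/r_0)$.
\end{proof}

Even singular integrals of the characteristic function of a smooth domain are bounded, because half-spaces do not contribute to them. This is well known from the theory of vortex patches \cite{BC}. Lemma~\ref{l.dini} lets us dispense with smoothness when the domain is a contact set.

\begin{proposition}\label{p.CZ}
Let $Z\in C_c^\infty(B_1)$ be even and orthogonal to all polynomials of degree at most two, and put $Z_s=s^{-d-2}Z(\cdot/s)$. Let $\ub$ solve \eqref{e.lap} in $B_1$, with $\|\ub-\ell\|_{L^\infty(B_1)}\leq M$ for some affine $\ell$. Then
\[
\sum_{k\geq3}|Z_{2^{-k}}*\ub(0)|\leq C(d)(1+M)\|Z\|_{L^\infty}.
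\]
\end{proposition}

\begin{proof}
Let $w(y)=\ub(y)+\ub(-y)$, so that $\Delta w(y)=2-\chi_{\varLambda(\ub)}(y)-\chi_{\varLambda(\ub)}(-y)$. Define
\[
\mathcal D(s)=\inf_{c\in\R}\fint_{B_s}|\Delta w-c|,\qquad\Phi(s)=s^{-2}\inf_{\deg q\leq2}\fint_{B_s}|w-q| .
\]
The assumptions on $Z$ give $|Z_s*\ub(0)|\leq C\|Z\|_{L^\infty}\Phi(s)$. It therefore suffices to sum $\Phi$.

\emph{Step 1.} We show that $\sum_{k\geq3}\mathcal D(2^{-k})\leq C(d)$. Let $D=\dist(0,\varGamma(\ub))$. Since $\mathcal D(s)=0$ for $s\leq D$, we may assume that $D<\frac18$. Choose $x_0\in\varGamma(\ub)$ with $|x_0|=D$ and apply Lemma~\ref{l.dini} in $B_{1/2}(x_0)$. Let $\theta$, $r_*$ and $\Pi$ now refer to this ball.

For $D<s\leq\frac18$ we have $B_s\subset B_{2s}(x_0)$. The choice $c=2$ gives
\[
\mathcal D(s)\leq C\theta(2s)\leq C\int_{2s}^{4s}\theta(r)\,\frac{dr}r ,
\]
which is summable over the dyadic $s$ with $2s>r_*$. If $2s\leq r_*$, we take $c=1$ instead. The function $\chi_\Pi(y)+\chi_\Pi(-y)$ equals one outside a slab of width at most $2D$. Hence
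\[
\mathcal D(s)\leq C\Bigl(\frac s{r_*}+\frac Ds\Bigr),
\]
which is summable over the dyadic $s\in(D,r_*/2]$.

\emph{Step 2.} Fix $s\leq\frac18$ and $c\in\R$. Let $w_1$ solve $\Delta w_1=\Delta w-c$ in $B_s$ with zero boundary values. Then $\fint_{B_s}|w_1|\leq Cs^2\fint_{B_s}|\Delta w-c|$. For any $q$ of degree at most two, the function $w-w_1-q$ has constant Laplacian. Its third derivatives in $B_{s/2}$ are therefore bounded by $Cs^{-3}\fint_{B_s}|w-w_1-q|$. By Taylor's formula,
\[
\Phi(\vartheta s)\leq C\vartheta\,\Phi(s)+C\vartheta^{-d-2}\mathcal D(s)\qquad\text{for }\vartheta\in(0,\tfrac12].
\]
Choose $\vartheta=2^{-m}$ with $C\vartheta\leq\frac12$, sum over finitely many dyadic scales, and absorb the first term on the right. The first $m$ values $\Phi(2^{-k})$ are at most $CM$, so Step 1 completes the proof.
\end{proof}

\subsection{A fourth-order perturbation of the obstacle problem}
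We now show that a fourth-order term changes a solution by a bounded amount, however large the domain is. The comparison in Step 1 below is the one behind penalization estimates such as \cite[Lemma 3.4]{AK}.

\begin{proposition}\label{p.stab}
Let $W\subset\R^d$ be bounded and open, and let $M\geq1$. Let $P$ be a homogeneous polynomial of degree four with coefficients bounded by $M$. Let $v\geq0$, $E_0$ and $E=(E_{ijk})$ be smooth in $W$, with
\[
|\nabla^2v|+|\nabla^4v|+|E_0|+|E|+|\nabla^3E|\leq M .
\]
Set
\[
H=P(\nabla)v+\partial_{ijk}E_{ijk},\qquad g=\Delta(v+E_0)-H,
\]
and suppose that
\begin{equation}\label{e.g}
g\leq1\ \text{ in }W,\qquad g=1\ \text{ in }\{v>M\}.
\end{equation}
Let $V\Subset W$ be a smooth domain with $r:=\dist(V,\partial W)\geq16$ and $\diam V\leq\gamma r$. Then the solution $\ub$ of \eqref{e.lap} in $V$ with $\ub=v$ on $\partial V$ satisfies
\[
\|v-\ub\|_{L^\infty(V)}\leq C(\gamma,M,d).
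\]
\end{proposition}

\begin{proof}
In this proof, constants may depend on $M$. The kernel $Z=P(\nabla)\sigma$ satisfies the assumptions of Proposition~\ref{p.CZ}, and $Z_s=P(\nabla)\sigma_s$. Moving two derivatives onto $v$ shows that
\begin{equation}\label{e.onescale}
|Z_s*v(x)|\leq C\qquad\text{whenever }B_s(x)\subset W .
\end{equation}
For $x\in W$, let $n(x)$ be the largest integer with $2^{n(x)}\leq\frac1{16}\dist(x,\partial W)$. Define
\[
S=\sup_{x\in W}\ \sum_{i=1}^{n(x)}|Z_{2^i}*v(x)| ,
\]
where an empty sum is zero. Since $W$ is bounded, $S$ is finite.

\emph{Step 1.} We prove that, for every admissible $V$,
\begin{equation}\label{e.step1}
\|v-\ub\|_{L^\infty(V)}\leq2S+C(\gamma,M,d).
\end{equation}
Choose $n\geq0$ with $2^n\leq r/16<2^{n+1}$, and define on $\overline V$
\[
z=\Bigl(\sigma^0+\sum_{i=1}^n\sigma_{2^i}\Bigr)*H .
\]
We have $|H|\leq C$ and $\|\nabla^3\sigma_s\|_{L^1}\leq C/s$. Hence
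\[
|z|\leq C+S+C\sum_{i\geq1}2^{-i}\leq C+S .
\]
By \eqref{e.sigma}, $\Delta z=H-\rho_{2^n}*H$. Moving derivatives onto $\rho_{2^n}$, and using the bounds on $\nabla^2v$ and $E$, gives $|\rho_{2^n}*H|\leq Cr^{-2}$. The solution of $\Delta z'=\rho_{2^n}*H$ in $V$ with zero boundary values thus satisfies $|z'|\leq C\gamma^2$. Consequently, $w=v+E_0-z-z'$ satisfies
\[
\Delta w=g,\qquad|w-v|\leq m:=S+C(1+\gamma^2)\qquad\text{in }V .
\]

On the set $\{\ub>w+m\}$ we have $\ub>v\geq0$, so $\Delta\ub=1\geq\Delta w$ there. Since $\ub\leq w+m$ on $\partial V$, the maximum principle shows that this set is empty. On the set $\{w-m-M>\ub\}$ we have $v>M$, so $\Delta w=1\geq\Delta\ub$ there. This set is empty for the same reason. This proves \eqref{e.step1}.

\emph{Step 2.} We bound $S$. Fix $x$ with $n(x)\geq1$, and let $D=\dist(x,\partial W)\geq32$. Step 1, applied with $V=B_{D/2}(x)$ and $\gamma=2$, gives a solution $\ub_x$ in $V$ with $|v-\ub_x|\leq2S+C$.

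Let $\ell$ be the affine Taylor polynomial of $v$ at $x$. Then $|\ub_x-\ell|\leq CD^2$ on $\partial V$. Since $0\leq\Delta\ub_x\leq1$, the same bound holds in $V$, with a constant independent of $S$. Proposition~\ref{p.CZ}, rescaled to the ball of radius $2^{n(x)+3}\in(D/4,D/2]$ around $x$, gives
\[
\sum_{i=1}^{n(x)}|Z_{2^i}*\ub_x(x)|\leq C .
\]
Now fix $j\geq1$. For $i\leq j$ we use \eqref{e.onescale}. For $i>j$ we replace $v$ by $\ub_x$ and use $\|Z_{2^i}\|_{L^1}\leq C4^{-i}$. This gives
\[
\sum_{i=1}^{n(x)}|Z_{2^i}*v(x)|\leq Cj+C+C4^{-j}(1+S).
\]
Take the supremum over $x$ and choose $j$ with $C4^{-j}\leq\frac12$. We find that $S\leq C$, and the proposition follows from \eqref{e.step1}.
\end{proof}

\subsection{The equation for local averages}
We use a kernel which averages periodic functions exactly, even against affine weights. This is the Strang--Fix property of splines \cite{SF}. Let $\beta=|Q|^{-2}\chi_Q*\chi_Q$. The translates of $|Q|\beta$ by $\mathcal L$ are the basis functions of multilinear interpolation. Hence, for affine $\ell$,
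\[
|Q|\sum_{z\in\mathcal L}\beta(x-y-z)\,\ell(y+z)=\ell(x).
\]
Multiplying by a periodic function $\varphi(y)\in L^1(Q)$ and integrating over $Q$, we obtain $\beta*(\varphi\ell)=\langle\varphi\rangle\ell$.

For a large $R_0$, set $\eta=\beta*\rho_{R_0}$ and $\tilde\eta=\beta*\rho_{4R_0}$. Since $\rho$ is even,
\begin{equation}\label{e.SF}
\eta*(\varphi\ell)=\tilde\eta*(\varphi\ell)=\langle\varphi\rangle\ell\qquad\text{for periodic $\varphi$ and affine $\ell$.}
\end{equation}
Define
\[
K(x,y)=\tilde\eta(x-y)-\phi_i(y)\,\partial_i\eta(x-y)+\psi_{ij}(y)\,\partial_{ij}\eta(x-y).
\]
Take $R_0\geq1$ so large that $\beta$ is supported in $B_{R_0/2}$. Then $\eta$ is supported in $B_{3R_0/2}$. On that ball $\tilde\eta\geq cR_0^{-d}$, whereas $|\nabla\eta|+|\nabla^2\eta|\leq CR_0^{-d-1}$. We may therefore fix $R_0=R_0(d,\lambda)$ so that $K\geq0$. By \eqref{e.SF}, the functions $\eta*(\phi_if)$ and $\eta*(\psi_{ij}f)$ are constant. Thus
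\begin{equation}\label{e.K}
K\geq0,\qquad\int K(x,y)f(y)\,dy=1,\qquad K(x,y)=0\ \text{ if }|x-y|\geq5R_0 .
\end{equation}

We need the following form of the large-scale $C^{1,1}$ estimate of \cite[Theorem 1.1]{AK}. Its proof in the periodic case is short.

\begin{lemma}\label{l.C11}
There is $R_1(d,\lambda)$ such that, if $R\geq R_1$ and $u\leq MR^2$ solves $Lu=f\chi_{\{u>0\}}$, $u\geq0$, in $B_R(x)$, then for some affine $\ell$
\[
\|u-T\ell\|_{L^\infty(B_{4R_0}(x))}+\|\nabla(u-T\ell)\|_{L^2(B_{2R_0}(x))}\leq C(1+M).
\]
\end{lemma}

\begin{proof}
By Caccioppoli's inequality it suffices to bound the first term. Let $D=\min\{\dist(x,\varLambda(u)),R/4\}$. If $D\leq8R_0$, take $\ell=0$ and use Lemma~\ref{l.rough}(i).

Otherwise $\sup_{B_D(x)}u\leq C(1+M)D^2$, either by the same lemma or by the hypothesis. Let $p(y)=|y-x|^2/(2d)$. By \eqref{e.poly}, the function $u-Tp-\psi_0$ is $L$-harmonic in $B_D(x)$. Apply \eqref{e.AL} to it with $r=4R_0$, and note that $|Tp+\psi_0|\leq C$ in $B_{4R_0}(x)$.
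\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Harnack's inequality, $u^\ep\leq C$ in $B_{15/16}$. If $\ep\geq1/C$, we may take $\ub=0$. Otherwise, pass to normalized coordinates and let $R=1/\ep$. Denote the rescaled solution by $u$, and let $V\Subset W$ be the images of $B_{3/4}$ and $B_{7/8}$. Lemma~\ref{l.C11} applies at every point of $W$, with radius $cR$ and $M\leq C$. Put $F=Lu=f\chi_{\{u>0\}}$.

\emph{Step 1. Bounds for the averages.} Let
\[
c_{ijkm}=\bigl\langle b_{ijk}\phi_m-\B_{ijk}\cdot(e_m+\nabla\phi_m)\bigr\rangle ,
\]
and define
\[
v=\eta*u,\qquad
E_{ijk}=\eta*(b_{ijk}u-\B_{ijk}\cdot\nabla u)-\langle b_{ijk}\rangle v-c_{ijkm}\partial_mv .
\]
These expressions are linear in $u$. If $u$ is replaced by $T\ell$ with $\ell$ affine, then \eqref{e.SF} gives $v=\ell$ and $E=0$. Therefore $\nabla^2v$, $E$ and $u-v-\phi\cdot\nabla v$ do not change when $T\ell$ is subtracted from $u$. At a given point of $W$, subtract the function $T\ell$ of Lemma~\ref{l.C11}. We obtain
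\begin{equation}\label{e.bounds}
|\nabla^2v|+|\nabla^4v|+|E|+|\nabla^3E|+|u-v-\phi\cdot\nabla v|\leq C\qquad\text{in }W .
\end{equation}

\emph{Step 2. The averaged equation.} Fix $x\in W$ and test $Lu=F$ with $T\zeta$, where $\zeta(y)=\eta(x-y)$. By the symmetry of $\a$ and the first identity in \eqref{e.LT},
\begin{align*}
\int F\,T\zeta
&=\int\Bigl(u\,\Delta\zeta+(b_{ijk}u-\B_{ijk}\cdot\nabla u)\,\partial_{ijk}\zeta\Bigr)\\
&=\Delta v(x)-\partial_{ijk}\bigl(\langle b_{ijk}\rangle v+c_{ijkm}\partial_mv+E_{ijk}\bigr)(x).
\end{align*}
The term containing $\langle b_{ijk}\rangle$ vanishes by the second identity in \eqref{e.LT}.

Let $E_0=-\beta*(\sigma_{2R_0}+\sigma_{4R_0})*F$. Then $|E_0|\leq C$, and \eqref{e.sigma} gives $\Delta E_0=(\tilde\eta-\eta)*F$. Adding this to the previous display, and writing $P(\xi)=c_{ijkm}\xi_i\xi_j\xi_k\xi_m$, we arrive at
\[
\Delta(v+E_0)-P(\nabla)v-\partial_{ijk}E_{ijk}=g,\qquad g(x):=\int K(x,y)F(y)\,dy .
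\]
By \eqref{e.K}, we have $g\leq1$, and $g(x)=1$ unless $B_{5R_0}(x)$ meets $\varLambda(u)$. In the latter case $v(x)\leq C$ by Lemma~\ref{l.rough}(i). Hence \eqref{e.g} holds with $M=M(d,\lambda)$.

\emph{Step 3. Conclusion.} Proposition~\ref{p.stab} gives a solution $\ub$ of \eqref{e.lap} in $V$ with $|v-\ub|\leq C$. In particular $\ub\leq CR^2$. Lemma~\ref{l.classical}(i) yields the $C^{1,1}$ bound of the theorem, so $|\nabla^2\ub|\leq C$ on the image of $B_{2/3}$. Interpolation on unit balls now gives $|\nabla v-\nabla\ub|\leq C$ on the image of $B_{1/2}$. There, by \eqref{e.bounds},
\[
|u-\ub-\phi\cdot\nabla\ub|\leq C .
\]
This is \eqref{e.main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.geom}]
We use the original coordinates. Since $\ub\geq0$ is bounded in $C^{1,1}(B_{2/3})$, we have $|\nabla\ub|\leq C\sqrt{\ub}$ in $B_{1/2}$. Thus \eqref{e.main} gives $|u^\ep-\ub|\leq C\ep(\ep+\sqrt{\ub})$, which implies \eqref{e.sqrt}. The statement on the positivity sets follows from \eqref{e.sqrt} and nondegeneracy.

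It suffices to prove \eqref{e.mink} for $C\ep\leq r\leq1/C$. Let $\{x_k\}$ be a maximal $2r$-separated subset of $\varGamma(u^\ep)\cap B_{3/8}$. The function $\sqrt{\ub}$ is Lipschitz. It is at most $C\ep$ at $x_k$, and at least $cr$ at some point of $B_{r/2}(x_k)$. Each of the disjoint balls $B_r(x_k)$ therefore contains a ball of radius $cr$ on which $0<\ub<Cr^2$. By Lemma~\ref{l.classical}(i), there are at most $Cr^{1-d}$ points $x_k$. The balls $B_{3r}(x_k)$ cover the set in \eqref{e.mink}.
\end{proof}

\section{Classification of entire solutions}\label{s.entire}

We begin with a simple remark. If $|\nabla^2w|\leq C$ in $\R^d$, then Taylor's formula and \eqref{e.SF} give $|\eta*(w+\phi\cdot\nabla w)-w|\leq C$. Together with interpolation, this shows that
\begin{equation}\label{e.invert}
|w(x)|\leq C+\sup_{B_{2R_0}(x)}|w+\phi\cdot\nabla w|,\qquad|\nabla w(x)|\leq C+C\sup_{B_1(x)}|w| .
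\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.entire}]
\emph{Step 1. Proof of (i).} For small $\ep$, the function $\ep^2u(\cdot/\ep)$ satisfies the hypothesis of Theorem~\ref{t.main}. Scaling back, we obtain solutions of \eqref{e.lap} on domains exhausting $\R^d$, each satisfying the bound in \eqref{e.assoc} on its domain. Their Hessians are uniformly bounded, and the functions themselves are locally bounded by \eqref{e.sqrt}. A subsequence converges in $C^1_{\mathrm{loc}}$ to the required $\ub$.

\emph{Step 2. Proof of (iii).} Let $w=u'-u$ and $m_\pm=\sup w_\pm$. By Lemma~\ref{l.rough}(iii), the functions $m_\pm-w_\pm$ are nonnegative supersolutions with infimum zero. By \eqref{e.wH},
\[
\fint_{B_r}(m_\pm-w_\pm)\to0\qquad\text{as }r\to\infty .
\]
Since $w_+w_-=0$, one of the numbers $m_\pm$ is zero. This proves the claim with $c=m_+-m_-$. If $u''$ gives the same constant as $u'$, then the pair $(u',u'')$ has constant zero, so $u''=u'$.

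\emph{Step 3. Proof of (ii) when $d\geq3$ and $\ub\to\infty$ at infinity.} The contact set is then compact, and $p=\ub+N*\chi_{\varLambda(\ub)}$ has Laplacian one and quadratic growth. Thus $p$ is a quadratic polynomial, and $\ub-p\to0$ at infinity. In particular $\nabla^2p$ is positive definite, with trace one.

The function $p^*=Tp+\psi_0$ satisfies $Lp^*=f$ and tends to infinity at infinity. Let $G>0$ be the solution of $-LG=k\chi_{B_1}$ that tends to zero at infinity; it exists by the Green function bounds of \cite{LSW}. Take $k$ so large that $p^*+G\geq0$.

For large $R$, let $u_R$ solve the obstacle problem in $B_R$ with boundary values $p^*$. We have $Lu_R\leq f$ everywhere, and $Lu_R=f$ wherever $u_R>p^*+G$. The maximum principle therefore gives $p^*\leq u_R\leq p^*+G$. A subsequence converges to an entire solution $u$ with $u-p^*\to0$ at infinity.

Let $\ub'$ be associated with $u$ by (i). Outside a large ball,
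\[
|(\ub'-p)+\phi\cdot\nabla(\ub'-p)|\leq C .
\]
By \eqref{e.invert}, $|\ub'-\ub|\leq C$ outside a large ball. Since $|\ub'-\ub|$ is subharmonic, this bound holds everywhere. Then $|\nabla\ub'-\nabla\ub|\leq C$ by \eqref{e.invert}. Hence \eqref{e.assoc} holds for the pair $(u,\ub)$, with a constant depending only on $(d,\lambda)$.

\emph{Step 4. Proof of (ii) when $d\geq3$.} By compactness, the set of $\ub$ for which \eqref{e.assoc} has a solution $u$ is closed under locally uniform convergence. It suffices to show that every entire solution is a limit of the solutions treated in Step 3.

A polynomial solution is the limit of $(1-s)\ub+s|x|^2/(2d)$ as $s\downarrow0$. Suppose instead that $\varLambda(\ub)$ has nonempty interior. By Theorem~\ref{t.EFW}, there are ellipsoids $\mathcal E_j$, all containing a fixed ball $B\subset\varLambda(\ub)$, such that $\chi_{\mathcal E_j}\to\chi_{\varLambda(\ub)}$ in $L^1_{\mathrm{loc}}$. This is also true if $\ub\equiv0$. Let $\ub_j$ be an entire solution with contact set $\mathcal E_j$. By convexity, it tends to infinity at infinity. A subsequence of $(\ub_j)$ converges to a function which has the same Laplacian as $\ub$ and vanishes on $B$. By unique continuation for harmonic functions, this limit is $\ub$.

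\emph{Step 5. Proof of (ii) when $d=2$.} Add a variable $x_3$, replace $\a$ by $\a\oplus1$, and regard $f$ and $\ub$ as functions on $\R^3$. Step 4 gives an entire solution $u$ in $\R^3$ satisfying \eqref{e.assoc}. Each translate $u(\cdot+se_3)$ is a solution within $2C_0$ of $u$. Let $c(s)$ be the corresponding constant in (iii). Then $c(ks)=kc(s)$ for all positive integers $k$, and $c$ is bounded. Hence $c\equiv0$ and $u$ does not depend on $x_3$.

Finally, in any dimension, let $(u,\ub)$ and $(u',\ub')$ satisfy \eqref{e.assoc}. By \eqref{e.invert}, $u-u'$ is bounded if and only if $\ub-\ub'$ is. This gives the bijection.

\emph{Step 6. Proof of (iv).} Let $\ub$ be given by (i). As in Corollary~\ref{c.geom}, $|\sqrt u-\sqrt{\ub}|\leq C$ in $\R^d$. By nondegeneracy, $\ub\not\equiv0$, and there is $C_1$ such that
\[
\{x:B_{C_1}(x)\subset\varLambda(\ub)\}\subset\varLambda(u)\subset\{\ub\leq C\}.
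\]
The same inclusions hold with $u$ and $\ub$ exchanged. Enlarging $C_0$, we may therefore assume that $\varLambda(\ub)$ contains a ball of radius $C_1$, and Theorem~\ref{t.EFW} applies. For each set in that theorem, every point is within a bounded distance of the center of an inscribed ball of radius $C_1$. For a paraboloid this holds because the curvatures tend to zero at infinity, and the other cases are clear. Hence $\varLambda(\ub)$ lies in a bounded neighborhood of $\varLambda(u)$.

Conversely, suppose that $\ub(x_j)\leq C$ and $\dist(x_j,\varLambda(\ub))\to\infty$. Let $y_j$ be the point of $\varLambda(\ub)$ nearest to $x_j$. Along a subsequence, $(x_j-y_j)/|x_j-y_j|\to\nu$ and $\ub(y_j+\cdot)\to\ub_\infty$. The convex function $\ub_\infty\geq0$ vanishes on some ball, by the previous paragraph. It also vanishes on the ray $\R_+\nu$, by the convexity of $\ub$. It therefore vanishes on an open subset of $\{x\cdot\nu>0\}$. But $\varLambda(\ub)$ is convex and $y_j$ is a nearest point, so $\Delta\ub_\infty=1$ in this half-space. This contradiction completes the proof.
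\end{proof}

We can now justify the definition of the planar solutions. Existence is part (ii) of the theorem. If $u-h_{e,t}-\phi\cdot\nabla h_{e,t}$ is bounded, then $u$ vanishes on a half-space by nondegeneracy. Two such solutions thus have $c=0$ in (iii), and they coincide. Hence $U_{e,t}$ is unique and satisfies \eqref{e.assoc} with $\ub=h_{e,t}$. By uniqueness and compactness, $U_{e,t}$ depends continuously on $(e,t)$ in the locally uniform topology, and
\begin{equation}\label{e.equiv}
U_{e,t}(\cdot+z)=U_{e,\,t-e\cdot z}\qquad\text{for }z\in\Z^d .
\end{equation}

\section{Large-scale and microscopic regularity of the free boundary}\label{s.fb}

From now on we use the original coordinates.

\subsection{Approximation by planar solutions}

\begin{proof}[Proof of Theorem~\ref{t.flat}]
Let $u^\ep$ be $\delta$-flat in the direction $e$, with $\delta$ small. By \eqref{e.main}, we have $|\ub-h_{e,0}|\leq C\delta$ in $B_{1/2}$. Thus Lemma~\ref{l.classical}(iii) applies after rescaling. Fix $x\in\varGamma(u^\ep)\cap B_{1/8}$, and let $y$ be a nearest point of $\varGamma(\ub)$.

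\emph{Step 1.} We show that $|x-y|\leq C\ep$. If $\ub(x)=0$, this follows from Corollary~\ref{c.geom}. Otherwise $0<\ub(x)\leq C\ep^2$, so $x\cdot e\leq C\sqrt\delta$. By nondegeneracy, $\ub$ vanishes in $B_{1/4}\cap\{z\cdot e\leq-C\sqrt\delta\}$. Hence $|x-y|\leq C\sqrt\delta$. Since $x-y$ is a positive multiple of $\nu=\nu(y)$, Lemma~\ref{l.classical}(iii) gives
\[
C\ep^2\geq\ub(x)\geq c|x-y|^2-C|x-y|^3\geq\tfrac c2|x-y|^2 .
\]

\emph{Step 2.} Let $U^\ep$ be the rescaled planar solution in \eqref{e.planar}. By \eqref{e.main}, \eqref{e.assoc} and Lemma~\ref{l.classical}(iii), both $u^\ep$ and $U^\ep$ differ from $h_y+\ep\phi^\ep\cdot\nabla h_y$ by at most $C(\ep^2+r^3)$ in $B_r(x)$, for $\ep\leq r\leq\frac1{16}$. This proves \eqref{e.planar} for $r\geq r_1:=\ep^{2/3}$.

Taking $r=2r_1$ and using nondegeneracy, we also find that, for $z\in B_{r_1}(x)$,
\begin{equation}\label{e.sides}
\begin{aligned}
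u^\ep(z)=U^\ep(z)=0&\qquad\text{if }(z-y)\cdot\nu\leq-C\ep,\\
u^\ep(z)>0&\qquad\text{if }(z-y)\cdot\nu\geq C\ep .
\end{aligned}
\end{equation}

\emph{Step 3.} The function $w=|u^\ep-U^\ep|$ is a subsolution, and $w\leq C\ep^2$ in $B_{r_1}(x)$. By \eqref{e.sides}, it vanishes on at least a quarter of $B_{r/2}(x)$ whenever $C\ep\leq r\leq r_1$. For such $r$, applying \eqref{e.wH} to $\sup_{B_r(x)}w-w$ gives
\[
\sup_{B_{r/2}(x)}w\leq(1-c)\sup_{B_r(x)}w .
\]
By iteration, there is $\alpha\in(0,\frac13]$ such that, for $\ep\leq r\leq r_1$,
\[
\sup_{B_r(x)}w\leq C\ep^2(r/r_1)^{3\alpha}=C\ep^{2-2\alpha}r^{3\alpha}\leq Cr^{2+\alpha}.\qedhere
\]
\end{proof}

\subsection{The free boundary at the scale $\ep$}
We need a version of Caffarelli's directional monotonicity argument \cite{C98} for variable coefficients; see also \cite[Chapter 4]{PSU}.

\begin{lemma}\label{l.cone}
For each $\tau\in(0,1)$ there is $\delta_1(\tau,d,\lambda)>0$ with the following property. Let the constants $(\b_0,g_0)$ satisfy \eqref{e.ell}, and let $h=g_0(x\cdot e)_+^2/(2e\cdot\b_0e)$. Suppose that $u\geq0$ solves $\nabla\cdot\b\nabla u=g\chi_{\{u>0\}}$ in $B_1$, and that
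\[
\|\b-\b_0\|_{C^2(B_1)}+\|g-g_0\|_{C^1(B_1)}+\|u-h\|_{L^\infty(B_1)}\leq\delta_1 .
\]
Then $\partial_\xi u\geq0$ in $B_{1/4}$ for every unit vector $\xi$ with $\xi\cdot e\geq\tau/2$.
\end{lemma}

\begin{proof}
Quadratic growth and Schauder estimates give $\|u\|_{C^{1,1}(B_{3/4})}\leq C$. By interpolation, $|\nabla u-\nabla h|\leq C\sqrt{\delta_1}$ in $B_{1/2}$. Let $w=2\tau^{-1}\partial_\xi u-u$. The same expression is nonnegative for $h$, so $w\geq-C\sqrt{\delta_1}/\tau$ in $B_{1/2}$. In $\varOmega(u)\cap B_{1/2}$, for small $\delta_1$,
\[
\nabla\cdot\b\nabla w=2\tau^{-1}\bigl(\partial_\xi g-\nabla\cdot(\partial_\xi\b\,\nabla u)\bigr)-g\leq-\frac1{2\lambda}.
\]
Fix $y\in\varOmega(u)\cap B_{1/4}$. For a small $c(d,\lambda)>0$, the function $w+c|x-y|^2$ is a supersolution in $\varOmega(u)\cap B_{1/4}(y)$. It is nonnegative on $\varGamma(u)$, where $w=0$. It is also nonnegative on $\partial B_{1/4}(y)$ if $\delta_1$ is small. By the minimum principle, $w(y)\geq0$.
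\end{proof}

Let $B$ be a ball. Suppose that $\varOmega(u)\cap B$ is preserved by moving inside $B$ in the directions $\xi$ with $\xi\cdot e\geq\tau/2$, and that $\varLambda(u)\cap B\neq\emptyset$. Then $\varGamma(u)$ is $\tau$-Lipschitz in $B$, because $\varLambda(u)\cap B$ is the intersection of $B$ with a union of translates of the opposite cone.

\begin{proof}[Proof of Theorem~\ref{t.question}(a) and (b)]
\emph{Step 1. Blow-up at the scale $\ep$.} Consider solutions $u^{\ep_j}$ which are $\delta_j$-flat in directions $e_j\to e$, with $\delta_j\to0$, and points $x_j\in\varGamma(u^{\ep_j})\cap B_{1/8}$. Write $x_j/\ep_j=z_j+y_j$ with $z_j\in\Z^d$ and $y_j\in[0,1)^d$, and set
\[
u_j=\ep_j^{-2}u^{\ep_j}(\ep_j(z_j+\cdot)).
\]
By Theorem~\ref{t.flat}, \eqref{e.equiv} and Lemma~\ref{l.classical}(iii), there are $\nu_j\to e$ and bounded $t_j$ such that
\begin{equation}\label{e.blow}
u_j-U_{\nu_j,t_j}\to0\qquad\text{locally uniformly.}
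\end{equation}
The coefficients may depend on $j$, provided that $\lambda$ does not. Passing to a subsequence, we assume that $t_j\to t$ and $y_j\to y$.

\emph{Step 2. Proof of (a).} Assume that no $U_{e,t}$ has a singular point, and that the second condition fails for some $\tau$. Then there is a sequence as in Step 1, with $e_j=e$, such that $\varGamma(u_j)$ is not $\tau$-Lipschitz in $B_{1/j}(y_j)$. By \eqref{e.blow}, $u_j\to U_{e,t}$ and $y\in\varGamma(U_{e,t})$.

The point $y$ is regular. Hence there is $r>0$ such that $r^{-2}U_{e,t}(y+r\,\cdot)$ satisfies the hypothesis of Lemma~\ref{l.cone} with $\delta_1/2$ in place of $\delta_1$. The lemma then applies to $r^{-2}u_j(y+r\,\cdot)$ for large $j$. Thus $\varGamma(u_j)$ is $\tau$-Lipschitz in $B_{r/4}(y)\supset B_{1/j}(y_j)$, a contradiction.

Conversely, let $y$ be a singular point of $U_{e,t}$. By \eqref{e.assoc}, the solutions $\ep^2U_{e,t}(\cdot/\ep)$ converge to $h_{e,0}$ uniformly in $B_1$. Their contact sets have density zero at the free boundary point $\ep y$. Their free boundaries are therefore not Lipschitz in any ball around this point.

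\emph{Step 3. Proof of (b).} Take $\lambda=2$, and let $u^\ep$ be $\delta$-flat in the direction $e$. We claim that, for small $\delta$ and every $x\in\varGamma(u^\ep)\cap B_{1/8}$, the function $\ep^{-2}u^\ep(x+\ep\,\cdot)$ satisfies the hypothesis of Lemma~\ref{l.cone} with $(\b_0,g_0)=(I,1)$ and the same $e$.

If not, take a sequence of counterexamples as in Step 1, with $\a_j\to I$ and $f_j\to1$ uniformly. The corresponding correctors tend to zero uniformly. By \eqref{e.blow} and \eqref{e.assoc}, a subsequence of $(u_j)$ converges to an entire solution of \eqref{e.lap} which lies within $C_0$ of $\frac12(z\cdot e-t)_+^2$. By the uniqueness of planar solutions for the Laplacian, it equals this function. Since $y$ is a free boundary point of the limit, $t=y\cdot e$. Thus $u_j(y_j+z)\to\frac12(z\cdot e)_+^2$ uniformly in $B_1$, which proves the claim.

It follows that $\partial_\xi u^\ep\geq0$ near every point of $\varGamma(u^\ep)\cap B_{1/8}$, whenever $\xi\cdot e\geq\tau/2$. A segment in $B_{1/8}$ which starts in $\varOmega(u^\ep)$ and has direction $\xi$ therefore cannot have a first zero of $u^\ep$. Hence $\varGamma(u^\ep)$ is $\tau$-Lipschitz in $B_{1/8}$.
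\end{proof}

\appendix
\section{A medium in which the contact set breaks into islands}\label{s.example}

We prove Theorem~\ref{t.question}(c). The idea is that the positivity set passes around a poorly conducting inclusion before it can enter it. Let $f\equiv1$. For a small $\kappa(d)>0$, let $\a$ be any smooth, periodic, symmetric and uniformly elliptic field such that
\begin{equation}\label{e.incl}
I\leq\a\leq2I\ \text{ outside }\Z^d+B_{1/4},\qquad\kappa I\leq\a\leq2\kappa I\ \text{ in }\Z^d+B_{1/8}.
\end{equation}
Choose a positive smooth scalar function which satisfies these inequalities with a margin, and approximate it uniformly by a trigonometric polynomial. This gives an analytic scalar field with an $L^\infty$-neighborhood on which \eqref{e.incl} holds.

For a solution $u$ with $\ep=1$ and for $z\in\Z^d$, write $S_z=\partial B_{1/3}(z)$ and $m(z)=\min_{S_z}u$.

\begin{lemma}\label{l.island}
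If $\kappa$ is small enough, the following holds. Let $u$ be a solution in $B_2(z)$, and let $z,z'\in\Z^d$ satisfy $|z-z'|\leq1$ and $m(z')\leq1$. Then $u=0$ in $B_{1/16}(z)$.
\end{lemma}

\begin{proof}
Since $d\geq2$, the union of $S_z$, $S_{z'}$ and the shortest segment joining them is connected. It lies at distance at least $\frac1{12}$ from $\Z^d+B_{1/4}$. A chain of Harnack inequalities, in the region where $I\leq\a\leq2I$, gives $\max_{S_z}u\leq C(d)$. As $u$ is a subsolution, $u\leq C(d)$ in $B_{1/3}(z)$.

In $B_{1/8}(z)$, the function $\kappa u$ solves the obstacle problem with matrix $\a/\kappa$ and right side one. If $u$ were positive at a point of $B_{1/16}(z)$, nondegeneracy would give $\kappa\sup_{B_{1/8}(z)}u\geq c(d)$. This is impossible when $\kappa<c(d)/C(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.question}(c)]
\emph{Step 1. Islands.} Let $u^\ep$ be $\delta$-flat with $\delta$ small, let $x\in\varGamma(u^\ep)\cap B_{1/8}$, and put $u=\ep^{-2}u^\ep(\ep\,\cdot)$. By \eqref{e.sides}, within distance $C$ of $x/\ep$ there is a lattice point with $m=0$ and another with $m>0$. On a shortest lattice path between them we find neighbors $z',z$ with $m(z')=0<m(z)$.

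By Lemma~\ref{l.island}, $u$ vanishes in $B_{1/16}(z)$, whereas it is positive on $S_z$. The component of $\varLambda(u)$ containing $z$ is therefore a compact subset of $B_{1/3}(z)$ with nonempty interior.

\emph{Step 2. Singular points.} Fix $e$. By \eqref{e.assoc} and nondegeneracy, $U_{e,t}\to\infty$ locally uniformly as $t\to-\infty$, while $U_{e,t}=0$ on $\overline B_{1/3}$ for large $t$. By continuity in $t$, there is a smallest $t_0$ with $\min_{S_0}U_{e,t_0}\leq1$. Then $\min_{S_0}U_{e,t}\geq1$ for all $t\leq t_0$, and Lemma~\ref{l.island} gives $U_{e,t_0}(0)=0$.

Let $t_*\leq t_0$ be the smallest $t$ for which $U_{e,t}$ has a zero in $\overline B_{1/3}$, and let $y$ be such a zero. Then $y\in B_{1/3}$. For $t<t_*$ we have $LU_{e,t}=1$ in $B_{1/3}$, and by continuity this also holds for $t=t_*$. Hence $\varLambda(U_{e,t_*})\cap B_{1/3}$ has measure zero, and $y$ is a singular free boundary point of $U_{e,t_*}$.
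\end{proof}

\end{document}
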